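\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\PV}{PV}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Poles of order $n-1$ of local zeta functions]{The poles of order $n-1$ of Igusa's local zeta function, essential curves and Newton polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polynomial in $n$ variables over an arbitrary $p$-adic field. We determine the real parts of the poles of order $n-1$ of its Igusa zeta function near a point. No good reduction or non degeneracy is assumed. Beyond the log canonical threshold, such a pole occurs if and only if an embedded resolution contains what we call an \emph{essential curve}. The reason is that every essential curve makes a strictly negative contribution, so that no cancellation is possible. For $n=2$ the proof works in every characteristic, and it gives the exact list of real parts of the poles of any plane curve in terms of Newton polygons.
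\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a non-archimedean local field with ring of integers $O$, uniformizer $\pi$ and residue field of cardinality $q$, and normalize the absolute value by $|\pi|=q^{-1}$. Let $f\in K[x_1,\dots,x_n]$, $n\ge 2$, be a non-constant polynomial with $f(0)=0$. To a locally constant function $\Phi$ with compact support in $K^n$ and a unitary character $\chi$ of $K^\times$ one attaches the local zeta function
\[
Z_\Phi(s,\chi,f):=\int_{K^n}\Phi(x)\,\chi(f(x))\,|f(x)|^s\,|dx|,\qquad \re(s)>0,
\]
where $O^n$ has measure one. We omit $\chi$ when it is trivial. \emph{Throughout the paper, either $K$ has characteristic zero or $n=2$.}

Igusa proved that $Z_\Phi(s,\chi,f)$ is rational in $q^{-s}$ \cite{I1}. An embedded resolution of $f$ with numerical data $(N_i,\nu_i)$ shows that the poles have order at most $n$ and real parts among the numbers $-\nu_i/N_i$. Most of these candidates are not poles. To decide which ones are is a basic problem of the theory, and it underlies the monodromy conjecture \cite{D}. Near the origin the first candidate is $-\lambda$, where $\lambda$ is the log canonical threshold, and it can be treated by positivity. At the other candidates the Laurent coefficients are sums of divergent integrals, which may vanish or cancel each other.

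This paper solves the problem for poles of order $n-1$, in every dimension. Such a pole with real part $-\alpha$ comes from curves in the resolution along which $n-1$ divisors with $\nu_i/N_i=\alpha$ meet. Consider those curves which have a rational point over the origin. We call one of them \emph{essential} if it is not contracted to the origin, or if the residue of $f^{-\alpha}dx$ along it has at least three zeros and poles (Definition \ref{def:ess}). Our main result (Theorem \ref{thm:main}) says the following for $\alpha>\lambda$ and test functions supported near the origin.
\begin{itemize}
\item If there is no essential curve, then no $Z_\Phi(s,\chi,f)$ has a pole of order $n-1$ or more on the line $\re(s)=-\alpha$.
\item If there is one, then the integral of $|f|^s$ over any small neighborhood of the origin has a pole of order exactly $n-1$ at $-\alpha$, and its leading coefficient is negative.
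\end{itemize}
The criterion involves neither $q$ nor the reduction of $f$. As a consequence, these poles satisfy the strong monodromy conjecture at every prime (Corollary \ref{cor:top}).

Our starting point is the work of Saia and Z\'u\~niga-Galindo \cite{SZ}. For arithmetically non degenerate curves they obtain a list of candidate poles from the geometric and arithmetic Newton polygons. Theorem \ref{thm:newton} gives, for every plane curve, the list of the actual poles in terms of such polygons.

The poles of plane curves over $p$-adic fields were studied through resolutions by Strauss, Meuser, Igusa, Loeser and Veys \cite{St}, \cite{M}, \cite{I2}, \cite{L}, \cite{V1}. Ibadula and Segers \cite{IS} then determined the real poles at all primes. Thus for $n=2$ and characteristic zero our main theorem is essentially known, and the idea of excluding cancellation by the signs of the residues comes from these papers. The topological zeta function of a curve is treated in \cite{V2}.

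In arbitrary dimension, Nicaise and Xu \cite{NX} proved that only $-\lambda$ can be a pole of order $n$. Esterov \cite{E} recently showed that the poles of order $n-1$ of the motivic zeta function are roots of the Bernstein--Sato polynomial. He works with the contribution of one curve at a time, and does not need to decide whether different contributions cancel. The inequality $\alpha_P\le1$ in Proposition \ref{prop:structure} is his corner theorem, due to Loeser \cite{L} for $n=2$. Our proof of that proposition follows the idea of \cite{NX} of tracing a stratum through a minimal model program. To our knowledge, for $n\ge3$ the determination of the poles of order $n-1$ is new even at primes of good reduction.

We do not determine the poles of order at most $n-2$, and we do not prove the monodromy conjecture for them. Our sign rule is false in that range (Remark \ref{rem:sharp}).

The paper is organized as follows. Section 2 collects the facts we use about resolutions, principal value integrals and minimal models. Section 3 treats three integrals in one variable, to which the general case will be reduced. Section 4 introduces essential curves and describes their geometry. Section 5 computes the contribution of each curve. Section 6 contains the main result and its applications.

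\section{Preliminaries}

\subsection{Embedded resolutions}\label{sub:res}

Put $X=\mathbb A^n_K$ and $D=\Div(f)$. We fix a projective birational morphism $h:Y\to X$, which is an isomorphism outside $D$, such that $Y$ is regular and $h^{-1}(D)$ has simple normal crossings. It exists by Hironaka's theorem in characteristic zero, and by blowing up closed points if $n=2$. Write
\[
h^*D=\sum_i N_iE_i,\qquad K_{Y/X}=\sum_i(\nu_i-1)E_i,
\]
with $E_i$ irreducible over $K$. All $N_i$ are positive. The \emph{ratio} of $E_i$ is $\nu_i/N_i$, and $\lambda$ is the least ratio of a component meeting $h^{-1}(0)$. A \emph{stratum} is an irreducible component of an intersection of some of the $E_i$. At a $K$-point, $Y$ and all strata are smooth.

The map $Y(K)\to K^n$ is proper. We can therefore fix a compact open neighborhood $U$ of the origin with the following two properties.
\begin{enumerate}
\item[(U1)] Every stratum with a $K$-point over $U$ has a $K$-point over $0$.
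\item[(U2)] If $C$ is a one-dimensional stratum not contracted by $h$, then $C(K)\cap h^{-1}(U)$ lies in a disjoint union of coordinate balls around the $K$-points of $C$ over $0$.
\end{enumerate}
The balls in (U2) can be taken as small as we wish.

\subsection{Principal value integrals}

Let $\mu$ be a measure on the $K$-points of a curve, defined outside a finite set. Suppose that near each point it has the form $c\,\rho(z)|dz|/|z|$ in a local coordinate $z$, where $\rho$ is a quasicharacter of $K^\times$ with $|\rho(z)|=|z|^a$ and $a\ne0$. Let $\Psi$ be locally constant with compact support. To define $\PV\int\Psi\mu$, one replaces the integral over a small ball around each missing point by the value at $t=0$ of the meromorphic continuation of $\int\Psi|z|^t\mu$. Explicitly,
\begin{equation}\label{eq:pv}
\PV\int_{\pi^eO}\rho(z)\frac{|dz|}{|z|}=
\begin{cases}
(1-q^{-1})\dfrac{\rho(\pi)^e}{1-\rho(\pi)}&\text{if $\rho$ is trivial on $O^\times$},\\[2mm]
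0&\text{otherwise}.
\end{cases}
\end{equation}
The result does not depend on the coordinates or on the balls. Near a point with $a>0$ it is the ordinary integral.

\subsection{Minimal models}

We recall four facts about varieties over an algebraically closed field of characteristic zero. Divisors have rational coefficients, and the terminology is that of \cite{KM}.

\begin{enumerate}
\item[(M1)] Let $(Y,B)$ be a $\mathbb Q$-factorial dlt pair, projective and birational over a normal affine variety $X$. Suppose that $B$ is numerically equivalent over $X$ to a klt boundary. Then a finite sequence of divisorial contractions and flips over $X$, each attached to a $(K+B)$-negative extremal contraction, makes $K+B$ nef over $X$. All pairs in the sequence are $\mathbb Q$-factorial and dlt. See \cite[Corollary 1.4.2]{BCHM} and \cite[Corollary 3.44]{KM}.

\item[(M2)] The log canonical centers of a dlt pair $(W,B)$ are the irreducible components of the intersections of components of $\lfloor B\rfloor$, and they are normal. If $C$ is a center of dimension one, the iterated Poincar\'e residue identifies $(K_W+B)|_C$ with $K_C+\Theta$. The coefficients $\Theta_P$ lie in $[0,1]$. They equal $1$ exactly at the points where $C$ meets a component of $\lfloor B\rfloor$ not containing $C$. See \cite[4.16--4.19]{Ko}.

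\item[(M3)] Let $g:W\to X$ be a proper birational morphism of normal varieties, and let $G$ be nef over $X$ with $g_*G\le0$. Then $G\le0$, and each fiber of $g$ is contained in $\Supp G$ or disjoint from it \cite[Lemma 3.39]{KM}.

\item[(M4)] Let $(W,B)$ be log canonical, and let $\varphi:W\to W'$ be projective with $\varphi_*\mathcal O_W=\mathcal O_{W'}$ and $-(K_W+B)$ ample over $W'$. If $V$ is a union of log canonical centers, then $R^1\varphi_*\mathcal I_V=0$ \cite[Theorem 11.1]{F}. Hence $V$ meets each fiber of $\varphi$ in a connected set.
\end{enumerate}

\section{Model cases}

The contribution of a curve will turn out to be a multiple of one of the following three integrals, or a sum of integrals of the second kind.

\subsection{The projective line with two singular points}

\begin{lemma}\label{lem:two}
If $|\rho(z)|=|z|^a$ with $a\neq0$, then $\PV\int_{\mathbb P^1(K)}\rho(z)|dz|/|z|=0$.
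\end{lemma}

\begin{proof}
Apply \eqref{eq:pv} to $z\in O$ and to $1/z\in\pi O$. If $\rho$ is not trivial on $O^\times$, both parts vanish. Otherwise they are $1-q^{-1}$ times $1/(1-\rho(\pi))$ and $\rho(\pi)^{-1}/(1-\rho(\pi)^{-1})$, whose sum is zero.
\end{proof}

\subsection{A neighborhood of a non-integrable singularity}

\begin{lemma}\label{lem:disc}
Let $a<0$. Let $\Psi$ be a real locally constant function with compact support in $K$, such that $\Psi(0)>0$ and $\Psi\le\Psi(0)$. Then $\PV\int_K\Psi(z)|z|^{a-1}|dz|<0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:two} the principal value equals the convergent integral $\int_K(\Psi(z)-\Psi(0))|z|^{a-1}|dz|$. The integrand is nowhere positive, and it is negative for large $z$.
\end{proof}

\subsection{The projective line with three or more singular points}

In characteristic zero the next inequality is essentially the sign of the residues found in \cite{IS}. Convexity gives a short proof, which does not depend on the relative position of the points.

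\begin{lemma}\label{lem:three}
Let $R_1,\dots,R_r\in K[z]$ be distinct monic irreducible polynomials of degrees $d_i$, with $\sum d_i\ge2$. Let $c_1,\dots,c_r>0$ satisfy $c:=\sum d_ic_i<1$. Then
\[
J:=\PV\int_{\mathbb P^1(K)}\prod_{i=1}^r|R_i(z)|^{-c_i}\,|dz|<0 .
\]
\end{lemma}

\begin{proof}
For large $z$ the integrand equals $|z|^{-c}$. Subtracting the integral of Lemma \ref{lem:two}, we obtain for a sufficiently large ball $\mathcal B$ around $0$
\[
J=\int_{\mathcal B}\prod_i|R_i(z)|^{-c_i}|dz|-\int_{\mathcal B}|z|^{-c}|dz| .
\]
Let $\theta_i$ be a root of $R_i$, and let $b_i$ be a point of $K$ closest to $\theta_i$. We may assume $b_i\in\mathcal B$. For $z\in K$ the ultrametric inequality gives $|R_i(z)|^{1/d_i}=|z-\theta_i|\ge|z-b_i|$. Together with the inequality of the arithmetic and geometric means, this yields
\[
\prod_i|R_i(z)|^{-c_i}\le\prod_i|z-b_i|^{-d_ic_i}\le\sum_i\frac{d_ic_i}{c}\,|z-b_i|^{-c}.
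\]
By translation invariance, the right side has the same integral over $\mathcal B$ as $|z|^{-c}$. Hence $J\le0$.

If some $d_i>1$, the first inequality is strict near $b_i$. If all $d_i=1$, then $r\ge2$ and the $b_i$ are distinct, so the second inequality is strict near $b_1$.
\end{proof}

\section{Curves of equal ratio and essential curves}

\subsection{Definitions}

Fix a rational number $\alpha>0$, and put
\[
a_i:=\nu_i-\alpha N_i,\qquad \Delta:=\sum_i(1-a_i)E_i .
\]
Then $K_Y+\Delta=h^*(K_X+\alpha D)$.

\begin{definition}
An \emph{$\alpha$-curve} is an irreducible component $C$ of $\bigcap_{i\in I}E_i$, where $I$ has $n-1$ elements and $a_i=0$ for all $i\in I$, such that $C$ has a $K$-point over the origin. It is \emph{vertical} if $h(C)=\{0\}$ and \emph{horizontal} otherwise. For a closed point $P\in C$ we put $\alpha_P:=a_j$ if $P\in E_j$ for some $j\notin I$, and $\alpha_P:=1$ otherwise.
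\end{definition}

Choose equations $y_i$ of the $E_i$, $i\in I$, at the generic point of $C$, and set
\[
u:=\Bigl(f\prod_{i\in I}y_i^{-N_i}\Bigr)\Big|_C,\qquad
\eta:=\operatorname{Res}_C\Bigl(\prod_{i\in I}y_i^{-\nu_i}\,dx\Bigr),\qquad
d_C:=\gcd_{i\in I}N_i .
\]
Here $u$ is a nonzero rational function and $\eta$ is a nonzero rational $1$-form on $C$. Replacing $y_i$ by $g_iy_i$ multiplies $u$ by $\prod g_i^{-N_i}$ and $\eta$ by $\prod g_i^{-\nu_i}$. Since $\nu_i=\alpha N_i$, the divisor $\Div\eta-\alpha\Div u$ does not depend on the $y_i$. Using local equations at $P$ and adjunction, we find
\begin{equation}\label{eq:orders}
\ord_P\eta-\alpha\ord_Pu=\alpha_P-1 .
\end{equation}
For the same reason, if $\chi^{d_C}=1$, the measure
\[
\mu_{C,\chi}:=\chi(u)\,|u|^{-\alpha}|\eta|
\]
is well defined on $C(K)$ outside a finite set. Near a $K$-point $P$ it is a constant multiple of $\chi(z)^m|z|^{\alpha_P-1}|dz|$ for some integer $m$.

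\begin{definition}\label{def:ess}
A closed point $P$ of an $\alpha$-curve is \emph{special} if $\alpha_P\ne1$. The curve is \emph{essential} if it is horizontal, or if it is vertical and the degrees over $K$ of its special points add up to at least three.
\end{definition}

The main result of this section is the following.

\begin{proposition}\label{prop:structure}
Let $\alpha>\lambda$, and let $C$ be an $\alpha$-curve.
\begin{enumerate}
\item If $C$ is horizontal, then $\alpha_P<0$ at every point $P$ over the origin.
\item If $C$ is vertical, there is an isomorphism $C\simeq\mathbb P^1_K$ such that $\alpha_\infty<0$ and $0<\alpha_P\le1$ for all $P\ne\infty$. Moreover,
\[
\sum_{P\neq\infty}\deg(P)(1-\alpha_P)=1+\alpha_\infty<1 .
\]
\item If $C$ is vertical and $\alpha_P=1$, then $d_C$ divides $\ord_Pu$.
\end{enumerate}
\end{proposition}

The displayed formula follows from \eqref{eq:orders} by taking degrees. We prove the other assertions first in characteristic zero, and then for $n=2$ in any characteristic.

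\subsection{Proof in characteristic zero}

The curve $C$ is smooth and has a $K$-point, so it is geometrically irreducible. If it has a unique geometric point with $\alpha_P<0$, that point is rational. We may therefore work over the algebraic closure of $K$.

\smallskip
\emph{Step 1. The choice of a model.} Let $B=\sum b_iE_i$, where $b_i=1$ if $E_i$ is exceptional and $b_i=\min(1,\alpha N_i)$ otherwise. Then
\[
G:=B-\Delta=\sum_{b_i=1}a_iE_i .
\]
Thus $G$ is supported on $\lfloor B\rfloor$, it satisfies $h_*G\le0$, and $K_Y+B$ is $\mathbb Q$-linearly equivalent to $G$ over $X$. We have $b_i=1$ for $i\in I$, so $C$ is a log canonical center of $(Y,B)$. It is not contained in $\Supp G$.

For small $\varepsilon>0$ the boundary $B-\varepsilon h^*D$ is klt, so we can run the program of (M1). Follow it as long as its steps are isomorphisms at the generic point of $C$, and let $W$ be the last model reached. Let $B_W$ and $G_W$ be the transforms of $B$ and $G$. The transform of $C$ is a smooth curve by (M2), and it is proper over $X$. It is therefore isomorphic to $C$, and we denote it by $C$ again.

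Write $(K_W+B_W)|_C=K_C+\Theta$, and call $P\in C$ a \emph{corner} if $\Theta_P=1$. For sufficiently divisible $m$, the form $f^{-m\alpha}(dx)^{\otimes m}$ is a rational section of $\mathcal O_W(m(K_W+B_W))$ with divisor $mG_W$. Its residue along $C$ is $u^{-m\alpha}\eta^{\otimes m}$. By \eqref{eq:orders},
\[
\alpha_P=1-\Theta_P+(G_W\cdot C)_P .
\]
By (M2), $\Supp G_W$ meets $C$ only at corners. Hence
\begin{equation}\label{eq:corner}
\alpha_P=
\begin{cases}
(G_W\cdot C)_P&\text{if $P$ is a corner},\\
1-\Theta_P\in(0,1]&\text{otherwise}.
\end{cases}
\end{equation}

\smallskip
\emph{Step 2. The case where $W$ is the end of the program.} Then $G_W$ is nef over $X$, so $G_W\le0$ by (M3). If the fiber of $W$ over $0$ were disjoint from $\Supp G_W$, then near that fiber $K_W+B_W$ would be the pullback of $K_X+\alpha D$. The pair $(X,\alpha D)$ would be log canonical at $0$, contrary to $\alpha>\lambda$.

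By (M3) the fiber is therefore contained in $\Supp G_W$. So $C$ is horizontal, and each of its points over $0$ is a corner with $\alpha_P<0$.

\smallskip
\emph{Step 3. The case where the program continues.} Then $C$ lies in the exceptional locus of the next extremal contraction $\varphi:W\to W'$. We claim that $\varphi(C)$ is a point.

Suppose not, and let $P$ be a general point of $C$. The fiber of $\varphi$ through $P$ contains a complete curve. Since $G_W$ is negative on that curve, the fiber meets $\Supp G_W$. The set $V=C\cup\Supp G_W$ is a union of log canonical centers. Its intersection with the fiber contains $P$ as an isolated point, and also contains a point of $\Supp G_W$. This contradicts (M4).

Thus $C$ is vertical, and
\[
\deg(K_C+\Theta)=G_W\cdot C<0 .
\]
It follows that $C\simeq\mathbb P^1$ and that $C$ has at most one corner. By \eqref{eq:corner} it has exactly one, and $\alpha_P<0$ there. Steps 2 and 3 together prove (1) and (2).

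\smallskip
\emph{Step 4. Points with $\alpha_P=1$.} Let $C$ be vertical and $\alpha_P=1$. Then $P$ is not the corner, and $\Theta_P=0$. No component of $B_W$ other than the $E_i$, $i\in I$, passes through $P$. Indeed, such a component is $\mathbb Q$-Cartier, and removing it from $B_W$ would make $\Theta_P$ negative, contrary to (M2). Hence $\Div f=\sum_{i\in I}N_iE_i$ on a neighborhood $W_0$ of $P$.

Let $\psi:\widetilde W\to W_0$ be the normalization in the field obtained by adjoining a $d_C$-th root of $f$. It is \'etale over the locus where $(W_0,B_W)$ has simple normal crossings. This locus contains all points of codimension one and the generic points of all log canonical centers. So $K_{\widetilde W}=\psi^*K_{W_0}$, and the comparison of discrepancies in \cite[Proposition 5.20]{KM} shows that $(\widetilde W,\psi^*B_W)$ is dlt.

Let $\widetilde C$ be a curve in $\widetilde W$ dominating $C$. Its function field is obtained by adjoining a $d_C$-th root of $u$, and (M2) gives an effective divisor $\widetilde\Theta$ with $K_{\widetilde C}+\widetilde\Theta=\psi^*(K_C+\Theta)$. At a point over $P$ with ramification index $e$, the coefficient of $\widetilde\Theta$ is $1-e$. Hence $e=1$, which means that $d_C$ divides $\ord_Pu$. \qed

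\subsection{Proof for $n=2$}

Let $E$ be any exceptional curve over the origin. It is a projective line over a finite extension $K_E$ of $K$. Form $\Delta$, $u$ and the numbers $\alpha_P$, $P\in E$, with $\alpha$ equal to the ratio of $E$. Then $(\Delta-E)|_E=\sum(1-\alpha_P)P$, and adjunction gives
\begin{equation}\label{eq:sum}
\sum_{P\in E}[K(P):K_E](1-\alpha_P)=2 .
\end{equation}

Let $Y'$ be the surface obtained from $X$ by blowing up the successive centers of $E$ until $E$ appears. Then $Y\to Y'$ is a composition of blow-ups of points. Every exceptional curve $F\ne E$ on $Y'$ has had a point blown up after its creation, so $K_{Y'}\cdot F\ge0$. Write the image of $\Delta$ on $Y'$ as $E+\alpha D'+\Gamma$, where $D'$ is the strict transform of $D$ and $\Gamma$ is supported on the curves $F\ne E$. Then
\[
\Gamma\cdot F=-(K_{Y'}+E+\alpha D')\cdot F\le0,
\]
with strict inequality if $F$ meets $E$. The intersection form on the exceptional curves is negative definite. Hence $\Gamma\ge0$, and every $F$ meeting $E$ occurs in $\Gamma$.

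Near $E$, the divisor $\Delta-E$ is the pullback of $\alpha D'+\Gamma$. Therefore
\begin{equation}\label{eq:le1}
\alpha_P\le1\quad\text{for all }P\in E .
\end{equation}
If equality holds, then $E$ is the only component of $\Div f$ through $P$ on $Y'$. For a suitable equation of $E$, the function $u$ is then a unit at $P$. This proves (3).

Now let $C$ be an $\alpha$-curve with $\alpha>\lambda$. If $h^{-1}(0)$ is a point, then $C$ meets a component of ratio $\lambda$ there, and (1) holds. Otherwise consider the dual graph whose vertices are the exceptional curves over $0$ and the branches of the strict transform at points over $0$. It is connected, and the branches are end vertices. Let $F_0$ be $C$, or any of its branches if $C$ is horizontal. Choose a path $F_0,F_1,\dots,F_r$ without repetitions to a vertex of ratio $\lambda$.

Suppose that the largest ratio on the path is attained at an inner vertex $E$. Then $\alpha_P\le0$ at the two points where $E$ meets its neighbors on the path. By \eqref{eq:sum} and \eqref{eq:le1} both numbers are zero, so the two neighbors have the same ratio as $E$. Repeating the argument, we find that the ratio is constant on the path, which contradicts $\alpha>\lambda$.

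Hence $F_1$ has ratio smaller than $\alpha$, that is, $\alpha_P<0$ at the point $P$ of $F_0\cap F_1$. This proves (1). If $C$ is vertical, then $K_C=K$ because $C$ has a $K$-point. Now \eqref{eq:sum} and \eqref{eq:le1} show that $P$ has degree one and that $0<\alpha_Q\le1$ at all other points $Q$. This proves (2). \qed

\section{Integrals of type $I(C,\Phi,\chi)$}

In this section $\alpha>\lambda$ and $\Phi$ is supported in $U$. By Proposition \ref{prop:structure}, no $K$-point over the origin lies on $n$ components of ratio $\alpha$, since at such a point an $\alpha$-curve would have $\alpha_P=0$. This is the statement proved in \cite{NX}. By (U1) the same holds over $U$. So for an $\alpha$-curve $C$ and a character with $\chi^{d_C}=1$ we can define
\[
I(C,\Phi,\chi):=\PV\int_{C(K)}(\Phi\circ h)\,\mu_{C,\chi}.
\]
Formulas of the following kind are standard, see \cite{I2}, \cite{Se}.

\begin{proposition}\label{prop:coef}
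We have
\[
\lim_{s\to-\alpha}(s+\alpha)^{n-1}Z_\Phi(s,\chi,f)=\sum_C\kappa_C\,I(C,\Phi,\chi),
\qquad \kappa_C:=\prod_{i\in I}\frac{1-q^{-1}}{N_i\log q},
\]
where $C$ runs over the $\alpha$-curves with $\chi^{d_C}=1$.
\end{proposition}

\begin{proof}
As in the proof of \cite[Theorem 8.2.1]{I1}, divide $h^{-1}(U)\subset Y(K)$ into finitely many products of balls in local coordinates $y_1,\dots,y_n$, on each of which
\[
f=\epsilon\prod_iy_i^{N_i},\qquad dx=\epsilon'\prod_iy_i^{\nu_i-1}dy,
\]
with $\chi(\epsilon)$, $|\epsilon|$, $|\epsilon'|$ and $\Phi\circ h$ constant. Here $(N_i,\nu_i)=(0,1)$ is allowed. The integral over such a box is $(\Phi\circ h)\chi(\epsilon)|\epsilon|^s|\epsilon'|$ times the product of the $n$ integrals
\[
\int\chi(y_i)^{N_i}|y_i|^{N_is+\nu_i-1}|dy_i| .
\]
By \eqref{eq:pv}, the $i$-th factor has a pole at $-\alpha$ exactly when its ball contains $0$, $\nu_i=\alpha N_i$ and $\chi^{N_i}=1$. The pole is then simple, with residue $(1-q^{-1})/(N_i\log q)$.

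At most $n-1$ factors have a pole. If exactly $n-1$ do, the corresponding coordinates vanish on an open piece of $C(K)$ for an $\alpha$-curve $C$ with $\chi^{d_C}=1$. The value at $-\alpha$ of the remaining factors is the principal value integral of $(\Phi\circ h)\mu_{C,\chi}$ over this piece. These pieces form a partition of $C(K)\cap h^{-1}(U)$, and the formula follows.
\end{proof}

\begin{proposition}\label{prop:sign}
Let $C$ be an $\alpha$-curve.
\begin{enumerate}
\item If $C$ is not essential, then $I(C,\Phi,\chi)=0$ whenever $\chi^{d_C}=1$.
\item If $C$ is essential, and $\Phi$ is real with $\Phi(0)>0$ and $\Phi\le\Phi(0)$, then $I(C,\Phi,1)<0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $C$ is horizontal. We take the balls in (U2) so small that on each of them $\mu_{C,1}$ is a positive multiple of $|z|^{\alpha_P-1}|dz|$. We have $\alpha_P<0$ by Proposition \ref{prop:structure}(1), so each ball contributes a negative number by Lemma \ref{lem:disc}. There is at least one ball.

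Suppose now that $C$ is vertical. Then $\Phi\circ h=\Phi(0)$ on $C$. Use the coordinate $z$ of Proposition \ref{prop:structure}(2), and let $R_P$ be the monic irreducible polynomial of a closed point $P\ne\infty$. By \eqref{eq:orders},
\[
|u|^{-\alpha}|\eta|=A\prod_{P\ne\infty}|R_P(z)|^{\alpha_P-1}|dz|
\]
with a constant $A>0$.

If $C$ is essential, its finite special points have total degree at least two. By Proposition \ref{prop:structure}(2) the numbers $c_P=1-\alpha_P$ satisfy the hypotheses of Lemma \ref{lem:three}, which gives (2).

If $C$ is not essential, then after a translation its special points lie in $\{0,\infty\}$. By Proposition \ref{prop:structure}(3) we have $u=cz^mg^{d_C}$ with $c\in K^\times$, $m\in\mathbb Z$ and $g\in K(z)$. Hence $\mu_{C,\chi}=A\chi(c)\chi(z)^m|z|^{\alpha_0-1}|dz|$, and (1) follows from Lemma \ref{lem:two}.
\end{proof}

\section{Main result}

\subsection{Poles of order $n-1$}

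\begin{theorem}[Main Theorem]\label{thm:main}
Let $K$ be a non-archimedean local field, and let $f\in K[x_1,\dots,x_n]$ be non-constant with $f(0)=0$. Assume that $K$ has characteristic zero or that $n=2$. Let $h$ be an embedded resolution of $f$, and let $U$ be a sufficiently small compact open neighborhood of the origin. The following holds for every $\alpha>\lambda$ and every $\Phi$ supported in $U$.
\begin{enumerate}
\item For every $\chi$, the poles of $Z_\Phi(s,\chi,f)$ on the line $\re(s)=-\alpha$ have order at most $n-1$.
\item If there is no essential $\alpha$-curve, they have order at most $n-2$.
\item If there is an essential $\alpha$-curve, and $\Phi$ is real with $\Phi(0)>0$ and $\Phi\le\Phi(0)$, then
\[
\lim_{s\to-\alpha}(s+\alpha)^{n-1}Z_\Phi(s,f)<0 .
\]
In particular, $-\alpha$ is a pole of order $n-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $\alpha$ is one of the ratios $\nu_i/N_i$. For real $\tau$ we have $Z_\Phi(s+i\tau,\chi,f)=Z_\Phi(s,\chi|\cdot|^{i\tau},f)$, so it suffices to consider the point $s=-\alpha$. Part (1) is contained in Proposition \ref{prop:coef}. By Proposition \ref{prop:sign}, the curves which are not essential contribute zero to the sum in that proposition. This gives (2). Under the hypotheses of (3) every essential curve contributes a negative number, which gives (3).
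\end{proof}

\begin{remark}\label{rem:sharp}
The sign rule does not extend to order $n-2$. Take $f=z^2(x^2+y^3)$, for which $\lambda=1/2$, and integrate over a small product of balls. By the theorem, the factor coming from $x^2+y^3$ has a simple pole at $-1$ with negative residue. By \eqref{eq:pv}, the factor coming from $z^2$ is negative at $-1$. So the product has a simple pole there with positive residue.
\end{remark}

In characteristic zero, fix an embedding of $K$ in $\mathbb C$. The local topological zeta function of $f$ \cite{DL} is
\[
Z_{\mathrm{top}}(s,f)=\sum_Je\bigl(E_J^\circ\cap h^{-1}(0)\bigr)\prod_{j\in J}\frac1{\nu_j+N_js}.
\]
Here the $E_j$ are the components over $\mathbb C$, the set $E_J^\circ$ consists of the points lying on exactly the $E_j$ with $j\in J$, and $e$ is the Euler characteristic.

\begin{corollary}\label{cor:top}
Let $K$ be any $p$-adic field and let $\alpha>\lambda$. If some $Z_\Phi(s,\chi,f)$, with $\Phi$ supported in $U$, has a pole of order $n-1$ with real part $-\alpha$, then $-\alpha$ is a pole of order $n-1$ of $Z_{\mathrm{top}}(s,f)$ and a root of the Bernstein--Sato polynomial of $f$ at $0$.

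Conversely, there is a finite extension $K_1$ of $K$ with the following property. If $-\alpha<-\lambda$ is a pole of order $n-1$ of $Z_{\mathrm{top}}(s,f)$, then the conclusion of Theorem \ref{thm:main}(3) holds over every finite extension of $K_1$.
\end{corollary}

\begin{proof}
Choose $K_1$ so that all geometric strata are defined over $K_1$, and those meeting $h^{-1}(0)$ have a rational point there. Essential curves remain essential after an extension of the field. The coefficient of $(s+\alpha)^{1-n}$ in $Z_{\mathrm{top}}$ is $\sum_CT_C/\prod_{i\in I}N_i$, where $C$ runs over the $\alpha$-curves over $K_1$ and $T_C$ is as follows.

For horizontal $C$, the number $T_C$ is the sum of the $1/\alpha_P$ over the geometric points above $0$, and it is negative. For vertical $C$, put $c_P=1-\alpha_P$ at the finite special geometric points, and $c=\sum c_P<1$. Then
\[
T_C=2+\sum_{P\in C}\Bigl(\frac1{\alpha_P}-1\Bigr)=\sum_{P\ne\infty}\Bigl(\frac{c_P}{1-c_P}-\frac{c_P}{1-c}\Bigr).
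\]
This is negative if $C$ is essential and zero otherwise. So $-\alpha$ is a pole of order $n-1$ of $Z_{\mathrm{top}}$ exactly when there is an essential $\alpha$-curve over $K_1$, and we conclude by Theorem \ref{thm:main}. Finally, every pole of order $n-1$ of $Z_{\mathrm{top}}$ is a root of the Bernstein--Sato polynomial by the main theorem of \cite{E}.
\end{proof}

\subsection{Local zeta functions for curves and Newton polygons}

Let $n=2$, with $K$ of any characteristic. We find the essential curves by Newton's classical algorithm, in a form which uses only unimodular substitutions.

A \emph{Newton chart} is a pair $(\nu,F)$, with $F\in K[x,y]$, obtained from $(1,f)$ by repeating the following step. Let $\gamma$ be a compact edge of the Newton polygon of $F$, with primitive normal vector $(k,l)$ and with ends $(i,j)$ and $(i',j')$, where $j<j'$. Put
\[
N_\gamma:=ki+lj,\qquad \nu_\gamma:=k\nu+l,
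\]
and write the face function as $F_\gamma=x^iy^jR(y^k/x^l)$ with $R\in K[z]$. Choose integers $k',l'\ge0$ with $kl'-lk'=1$. Each root $\theta\in K$ of $R$ gives the new chart
\begin{equation}\label{eq:chart}
\Bigl(\nu_\gamma,\ F\bigl(x^k(\theta+y)^{k'},\,x^l(\theta+y)^{l'}\bigr)\Bigr).
\end{equation}
The substitution is birational. In each chart, $f$ becomes $F$ and the standard area form becomes $x^{\nu-1}dx\wedge dy$ times a unit.

The polygon of the first chart is the geometric Newton polygon of \cite{SZ}. The edges of the charts of the second generation correspond to the vertices of the arithmetic Newton polygons of \cite{SZ}. In the notation of that paper, $\tau=l/k$ and $\nu_\gamma/N_\gamma=(a+b+\tau)/(\mathcal D+\mathcal E\tau)$.

\begin{definition}
An edge $\gamma$ is \emph{removable} if $F_\gamma$ has one of the forms
\[
c\,x^{i'}(y-\theta x^l)^e,\qquad c\,y^j(x-\theta y^k)^e,\qquad c\,\ell_1^{e_1}\ell_2^{e_2},
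\]
where $c,\theta\in K^\times$ and $\ell_1,\ell_2$ are linear forms over $K$.
\end{definition}

A \emph{rational branch of multiplicity $N$} is a $K$-point over the origin of the strict transform of a factor which occurs in $f$ with multiplicity $N$.

\begin{theorem}\label{thm:newton}
Let $f\in K[x,y]$ be any non-constant polynomial with $f(0,0)=0$, and let $\Phi$ be the characteristic function of a sufficiently small compact open neighborhood of the origin. The set of real parts of the poles of $Z_\Phi(s,f)$ consists exactly of
\begin{enumerate}
\item the number $-\lambda$;
\item the numbers $-\nu_\gamma/N_\gamma$, where $\gamma$ is a non-removable edge of a Newton chart;
\item the numbers $-1/N$, where $N$ is the multiplicity of a rational branch.
\end{enumerate}
Each of these numbers is itself a pole. Those different from $-\lambda$ are simple poles with negative residue.
\end{theorem}

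\begin{proof}
Let $\alpha$ be the least ratio of a component having a $K$-point over the origin. If $\alpha>\lambda$, Proposition \ref{prop:structure} would give such a point on a component of smaller ratio. So $\alpha=\lambda$. The integral $Z_\Phi(s,f)$ then converges for $s>-\lambda$ and is unbounded as $s\to-\lambda$, so $-\lambda$ is a pole.

The horizontal curves give the numbers in (3). Since we may use a resolution containing any given divisor over the origin, Theorem \ref{thm:main} reduces the rest to the following claim: the vertical essential curves of ratio greater than $\lambda$ correspond to the non-removable edges with $\nu_\gamma/N_\gamma>\lambda$.

\smallskip
\emph{The curve attached to an edge.} Given $\gamma$, put $x=t^kz^{k'}$ and $y=t^lz^{l'}$. The divisor $E_\gamma=\{t=0\}$ has coordinate $z=y^k/x^l$ and numerical data $(N_\gamma,\nu_\gamma)$. On it, $u=z^{k'i+l'j}R(z)$, and $\eta$ is a constant multiple of $z^{k'\nu+l'}dz/z$. Let $\alpha=\nu_\gamma/N_\gamma$. By \eqref{eq:orders}, the special points other than $0$ and $\infty$ are the zeros of $R$, and
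\[
\alpha_0=\frac{1-\alpha j}{k},\qquad \alpha_\infty=\frac{\nu-\alpha i'}{l}=\frac{\nu j'-i'}{ki'+lj'} .
\]
Thus $0$ is special unless $k=1$ and $j=0$.

To treat $\infty$, we show that $(\nu-1)j'\le i'$ for every vertex $(i',j')$ of every chart. It is enough to check this at the leftmost vertex, and it is trivial in the first chart. The leftmost vertex of \eqref{eq:chart} is $(N_\gamma,e)$, where $e\le j'/k$ is the multiplicity of $\theta$. By induction,
\[
(\nu_\gamma-1)e\le\nu j'+(l-1)j'\le i'+lj'\le N_\gamma .
\]
It follows that $\alpha_\infty\le j'/(ki'+lj')$, and that $i'=0$ forces $\nu=1$. Thus $\infty$ is special unless $l=1$ and $i'=0$.

Suppose that $\alpha>\lambda$ and that $E_\gamma$ is not essential. If $R$ has a single zero, of degree one, then $0$ or $\infty$ is not special, and $F_\gamma$ has the first or the second removable form. Otherwise the zeros of $R$ have total degree two, and neither $0$ nor $\infty$ is special. The point with $\alpha_P<0$ is then a rational zero of $R$. So both zeros are rational, and $F_\gamma$ has the third form. Conversely, each of the three forms leaves at most two special points, all of them rational.

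\smallskip
\emph{Every vertical essential curve comes from an edge.} Let $E$ be such a curve, and let $(k,l)$ be the primitive vector proportional to $(\ord_Ex,\ord_Ey)$. If $z=y^k/x^l$ is not constant on $E$, then $E$ is the divisor $t=0$. Otherwise $z$ has a constant value $\theta\in K^\times$ on $E$, and $E$ is centered at the origin after the substitution \eqref{eq:chart}. Each substitution lowers the positive integer $\ord_E(dx\wedge dy)$, so the first case occurs after finitely many steps.

The initial form of $F$ for the last vector $(k,l)$ is not a monomial, since otherwise only $0$ and $\infty$ could be special. Suppose that at an earlier step $(k,l)$ is not normal to an edge, or $\theta$ is not a root of $R$. Then $F$ is a unit times a power of $x$ from that step on, and the last initial form is a monomial. Hence all the steps produce Newton charts, and $E=E_\gamma$ for an edge $\gamma$.
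\end{proof}

\begin{example}
We return to the two model curves of \cite{SZ}. Assume that $K$ has characteristic different from $2$; its residue characteristic is arbitrary.

For $f=(y^3-x^2)^2+x^4y^4$, the first edge has ratio $5/12$. All its $\alpha_P$ are positive, so this is $\lambda$. The next chart has the face function $x^{12}(y^2+x^8)$, of ratio $9/20$, and all later edges are removable. So $-5/12$ and $-9/20$ are poles, whereas the candidate $-1/2$ of \cite{SZ} is not the real part of a pole.

For $g=(y^3-x^2)^2(y^3-ax^2)+x^4y^4$, with $a\ne0,1$, the first edge gives $\lambda=5/18$. The root $1$ leads to the face function $x^{18}((1-a)y^2+x^2)$, of ratio $3/10$. The root $a$ leads to a removable edge of ratio $7/20$, and all later edges are removable. So $-5/18$ and $-3/10$ are poles, whereas the candidates $-1/3$, $-1/2$ and $-7/20$ are not real parts of poles.

Both curves are smooth away from the origin. The integral over $O^2$ therefore differs from the local one only by poles on $\re(s)=-1$, and the same conclusions hold for it.
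\end{example}

\begin{thebibliography}{BCHM}

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).

\bibitem[D]{D} J. Denef, Report on Igusa's local zeta function, S\'eminaire Bourbaki 741, Ast\'erisque 201--203 (1991).

\bibitem[DL]{DL} J. Denef and F. Loeser, Caract\'eristiques d'Euler--Poincar\'e, fonctions z\^eta locales et modifications analytiques, J. Amer. Math. Soc. 5 (1992).

\bibitem[E]{E} A. Esterov, The monodromy conjecture for high-order poles, and norms of residue antiderivatives, arXiv:2610.22111.

\bibitem[F]{F} O. Fujino, Fundamental theorems for the log minimal model program, Publ. Res. Inst. Math. Sci. 47 (2011).

\bibitem[IS]{IS} D. Ibadula and D. Segers, Determination of the real poles of the Igusa zeta function for curves, Rev. Mat. Complut. 25 (2012).

\bibitem[I1]{I1} J.-I. Igusa, An introduction to the theory of local zeta functions, AMS/IP Studies in Advanced Mathematics 14, 2000.

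\bibitem[I2]{I2} J.-I. Igusa, Complex powers of irreducible algebroid curves, in: Geometry today (Rome, 1984), Progr. Math. 60, 1985.

\bibitem[Ko]{Ko} J. Koll\'ar, Singularities of the minimal model program, Cambridge Tracts in Mathematics 200, 2013.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, Birational geometry of algebraic varieties, Cambridge Tracts in Mathematics 134, 1998.

\bibitem[L]{L} F. Loeser, Fonctions d'Igusa $p$-adiques et polyn\^omes de Bernstein, Amer. J. Math. 110 (1988).

\bibitem[M]{M} D. Meuser, On the poles of a local zeta function for curves, Invent. Math. 73 (1983).

\bibitem[NX]{NX} J. Nicaise and C. Xu, Poles of maximal order of motivic zeta functions, Duke Math. J. 165 (2016).

\bibitem[SZ]{SZ} M. J. Saia and W. A. Z\'u\~niga-Galindo, Local zeta function for curves, non degeneracy conditions and Newton polygons, Trans. Amer. Math. Soc. 357 (2005), arXiv:math/0107189.

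\bibitem[Se]{Se} D. Segers, On the smallest poles of Igusa's $p$-adic zeta functions, Math. Z. 252 (2006).

\bibitem[St]{St} L. Strauss, Poles of a two-variable $P$-adic complex power, Trans. Amer. Math. Soc. 278 (1983).

\bibitem[V1]{V1} W. Veys, On the poles of Igusa's local zeta function for curves, J. London Math. Soc. 41 (1990).

\bibitem[V2]{V2} W. Veys, Determination of the poles of the topological zeta function for curves, Manuscripta Math. 87 (1995).

\end{thebibliography}

\end{document}
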